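\documentclass[10pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{\scshape Theorem}
\newtheorem{proposition}[theorem]{\scshape Proposition}
\newtheorem{lemma}[theorem]{\scshape Lemma}
\theoremstyle{definition}
\newtheorem{remark}{\scshape Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\B{\mathbb B}
\def\e{\varepsilon}
\def\p{\partial}
\def\cO{\mathcal O}
\def\cA{\mathcal A}
\def\cJ{\mathcal J}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\cU{\mathcal U}
\def\cV{\mathcal V}
\def\cW{\mathcal W}
\def\cZ{\mathcal Z}
\def\bu{\mathbf u}
\def\bk{\mathbf k}
\def\bc{\mathbf c}
\def\M{\mathsf M}
\def\dd{\mathfrak d}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}
\def\curl{\operatorname{curl}}
\def\av#1{\langle #1\rangle}
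\def\step#1{\par\medskip\noindent{\bf #1}}

\title{Thin vortex patches and the vortex filament conjecture\\ for the 3-D Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} {\small We prove the vortex filament conjecture for the 3-D incompressible Euler equations. For every smooth, closed, embedded solution of the binormal flow on a compact time interval, we construct smooth, unforced, finite-energy Euler flows whose vorticity lies in a tube of radius $O(\e)$ and converges to the given filament, once time is rescaled by $|\log\e|$. These flows come from 3-D vortex patches with $H^{k-0.5}$ boundary and $H^k$ velocity on each side, $k\ge4$, which we follow for about $\e^{-2}/|\log\e|$ revolutions of the core.}

\tableofcontents

\section{Introduction}

\subsection{The Euler equations and the 3-D vortex patch problem}
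We study finite-energy solutions of
\begin{equation}\label{euler}
u_t+\nabla_uu+\nabla P=0\,,\qquad \div u=0\qquad\text{in }\R^3\,,
\end{equation}
with vorticity $\omega=\curl u$. A {\it 3-D vortex patch} is a solution whose vorticity vanishes outside a bounded region, is regular inside it, and is tangent to its boundary $\Gamma(t)$. In the plane, patch boundaries stay regular for all time, by Chemin \cite{Ch} and Bertozzi \& Constantin \cite{BC}. In three dimensions, local existence is due to Gamblin \& Saint Raymond \cite{GS}. Coutand \& Shkoller \cite{CS} gave a Lagrangian theory which propagates $H^{k-0.5}$ regularity of $\Gamma(t)$ and $H^k$ regularity of $u$ on each side.

For a tube of radius $\e$ and circulation of order one, the vorticity has size $\e^{-2}$. The local theory therefore reaches at best times of order $\e^2$, during which the tube hardly moves.

\subsection{The vortex filament problem}
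In 1906, Da Rios \cite{DR} derived formally that the axis of such a tube moves by the {\it binormal flow}
\begin{equation}\label{BF}
\gamma_\tau=\gamma_s\times\gamma_{ss}\,,\qquad |\gamma_s|=1\,.
\end{equation}
For circulation $2\pi$, the slow time is
\[
\tau=\Lambda t\,,\qquad \Lambda=\tfrac12|\log\e|\,.
\]
The {\it vortex filament conjecture}, as formulated by Jerrard \& Seis \cite{JS} and by D\'avila, del Pino, Musso \& Wei \cite{DDMW}, asks for true solutions of \eqref{euler} whose vorticity concentrates on a given solution of \eqref{BF} for $0\le\tau\le T$.

Jerrard \& Seis proved that vorticity which {\it remains} suitably concentrated near a curve must follow \eqref{BF}. Unconditional results rely on a continuous symmetry: see Fraenkel \cite{Fr} and Guo, Jeong \& Zhao \cite{GJZ} for rings, and \cite{DDMW} for helices. For viscous filaments, see \cite{BGH,FV,FIV,GaS}, and for the Gross--Pitaevskii equation, see \cite{DJMW}. The general case is listed as open in \cite{DJMW} and in the survey \cite{DMV}.

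\subsection{Statement of the main results}
By scaling, we may assume that the curve has length $2\pi$.

\begin{theorem}[The vortex filament conjecture]\label{thm1}
Let $\gamma\in C^\infty(\mathbb S^1\times[0,T];\R^3)$ solve \eqref{BF}, with $\gamma(\cdot,\tau)$ embedded for each $\tau$. For all small $\e>0$ there are a finite-energy solution $u^\e\in C^\infty(\R^3\times[0,T/\Lambda])$ of \eqref{euler} and curves $\gamma^\e$, converging to $\gamma$ in $C^\infty(\mathbb S^1\times[0,T])$, with the following properties. The vorticity $\omega^\e(\cdot,\tau/\Lambda)$ is supported within distance $2\e$ of $\gamma^\e(\cdot,\tau)$ and is bounded by $3\e^{-2}$. For every continuous vector field $\phi$,
\begin{equation}\label{conv}
\int_{\R^3}\phi\cdot\omega^\e(x,\tau/\Lambda)\,dx\ \longrightarrow\ 2\pi\int_{\mathbb S^1}\phi(\gamma(s,\tau))\cdot\gamma_s(s,\tau)\,ds\qquad\text{uniformly in }\tau\in[0,T]\,.
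\end{equation}
\end{theorem}

We deduce this from a more precise statement on patches.

\begin{theorem}[Long-time existence of thin 3-D vortex patches]\label{thm2}
Suppose in addition that $\gamma(\cdot,0)$ is real analytic, and let $k\ge4$. For all small $\e$ there is a vortex patch solution on $[0,T/\Lambda]$ such that the patch is a solid torus, $\Gamma(t)$ is of class $H^{k-0.5}$, and $u(\cdot,t)$ is of class $H^k$ on each side of $\Gamma(t)$. There are curves $\gamma^\e=\gamma+O(1/\Lambda)$, in every $C^n$ norm, such that $\Gamma(\tau/\Lambda)$ surrounds $\gamma^\e(\cdot,\tau)$ at distance $\e(1+O(1/\Lambda))$. In the patch,
\[
\omega=2\e^{-2}\big(\gamma_s+O(1/\Lambda)\big)\,,
\]
where $\gamma_s$ is taken at the nearest point of the curve. Moreover, \eqref{conv} holds.
\end{theorem}

\begin{remark}
No symmetry or smallness is assumed. The curve may have any knot type, and $T$ may be any time before its first self-intersection.
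\end{remark}

\begin{remark}
These are existence theorems, and the initial data are carefully prepared. We do not claim that every concentrated initial vorticity follows \eqref{BF}. Thin rings are linearly unstable \cite{WT,FH}, and the curvature instability of \cite{FH} can amplify an error by $\exp(c/(\e\Lambda))$ in the time considered here.
\end{remark}

\noindent
{\bf Notation.} $D$ is the unit disc. For $a\in D$ we use polar coordinates $(r,\theta)$ and write $\psi=r^2$, $d=1-r$ and $a^\perp=(-a_2,a_1)$. The Lie derivative along $\p_\theta$ is $\cR$. The average of a function or tensor over rotations is $\av{\cdot}$, and the average in $s$ is $\M$. Subscripts $r,\theta,s,z,t,\tau$ on maps and scalar functions denote derivatives. Constants do not depend on $\e$, which is always taken sufficiently small.

\subsection{Outline of the paper}
The core of our tube is close to Rankine's vortex, whose linear oscillations are neutral \cite{Ke}. Section \ref{sec2} writes the Euler equations as an equation for an embedding of a solid torus.

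Section \ref{sec3} constructs approximate solutions of arbitrary order. The nonlocal part of the Biot--Savart law stretches the tube unevenly, while the rotating core resists changes of area; this conflict is known from the formal theory \cite{CT,KT,CG}. We resolve it with a nonlinear boundary layer of thickness $\e^2\Lambda$ at the edge of the patch.

Section \ref{sec4} shows that the linearized equation loses only a power of $\e$ on functions that are analytic in $s$ and in $t/\e$. Instabilities of the core cost one $s$-derivative, and those of the layer cost one derivative $\e\p_t$, while the elapsed time is only $T/\Lambda$. Slow bending and area waves need a separate argument, based on conservation laws.

Theorems \ref{thm2} and \ref{thm1} are proved in Sections \ref{sec5} and \ref{sec6}.

Several ingredients are borrowed. Correcting a high-order approximation by a linear estimate follows Grenier \cite{Gr}. Controlling fast modes by time derivatives is the bounded derivative principle of Kreiss \cite{Kr}. Tangential analyticity was used for thin vortex layers in \cite{BP,EFM}, and our weighted norms are those of the abstract Cauchy--Kovalevskaya theorem \cite{Ni}. The two-phase elliptic description of the Lagrangian velocity comes from \cite{CS}.

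\section{A Lagrangian formulation for thin vortex patches}\label{sec2}

\subsection{The reference curve}\label{sec21}
Until Section \ref{sec6}, $\gamma_0$ denotes the curve of Theorem \ref{thm2}. Its curvature in a parallel normal frame solves the cubic Schr\"odinger equation \cite{Ha}, and the holonomy of this frame is constant in time. After a Galilean transformation we obtain a periodic solution $\mathsf q$. It is smooth, global, and depends continuously on the data \cite{Bo}.

Analyticity persists. Indeed, let $\|\mathsf q\|_\rho=\sum e^{\rho|j|}|\hat{\mathsf q}_j|$ and $\Delta=\|\mathsf q\|_\rho-\|\mathsf q\|_0$. Then $|\Delta_\tau|\le C\big((\|\mathsf q\|_0+\Delta)^3-\|\mathsf q\|_0^3\big)$, and $\Delta(0)\to0$ as $\rho\to0$. So $\gamma_0$ is holomorphic in a strip around the real $s$-axis, smooth in $\tau$, and embedded, for $\tau$ near an interval $[-\tau_0,T]$ with $\tau_0>0$. We set
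\[
t_0=-\tau_0/\Lambda\,,\qquad t_1=T/\Lambda\,.
\]

For a curve $\gamma$ near $\gamma_0$ with constant speed $|\gamma_s|=L(\tau)$, let $e_3=\gamma_s/L$ and $\varrho=L^{-1/2}$. Let $(e_1,e_2)$ be the image of the parallel frame of $\gamma_0$ under the shortest rotation taking $\p_s\gamma_0$ to $e_3$. If $\gamma-\gamma_0=O(1/\Lambda)$ with derivatives, then the twist $\p_se_1\cdot e_2$ is $O(1/\Lambda)$.

The reference solid torus $\B$ is $D\times\R$ with $(a,s+2\pi)$ identified with the appropriate fixed rotation of $(a,s)$, so that $a_1e_1+a_2e_2$ is well defined on $\B$. Functions of $(\psi,s)$ are $2\pi$-periodic in $s$.

\subsection{The equation for the embedding}
Let $q,\Omega,W$ be functions of $(\psi,s,t)$, and set
\begin{equation}\label{ref}
\beta=2r\,dr\wedge(d\theta-q\,ds)\,,\qquad \bu=\Omega\,\p_\theta+W\p_s\,,\qquad\text{where}\quad q_t+(qW)_s=\Omega_s\,.
\end{equation}
The last condition says that $\beta_t+L_\bu\beta=0$. An embedding $X:\B\to\R^3$ carries $\beta$ to a divergence-free vorticity of flux $2\pi$, tangent to the boundary of $X(\B)$. This vorticity equals $2(X_s+qX_\theta)/\det\nabla X$ in $X(\B)$, and zero outside. Its Biot--Savart velocity $u$ satisfies $u\circ X=U[X]$, where
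\begin{equation}\label{BS}
U[X](y)=\frac1{2\pi}\int_\B(X_s+qX_\theta)(y')\times\frac{X(y)-X(y')}{|X(y)-X(y')|^3}\,dy'\,.
\end{equation}
If the residual
\begin{equation}\label{res}
R=X_t+\Omega X_\theta+WX_s-U[X]
\end{equation}
vanishes, then the vorticity is transported by $u$, and $u$ is a vortex patch solution of \eqref{euler}. We write $\cJ=\e^{-2}\det\nabla X$ and $J=\av\cJ$. Since $\div u=0$,
\begin{equation}\label{vol}
\cJ_t+\div(\cJ\bu)=\div\big(\cJ(\nabla X)^{-1}R\big)\,.
\end{equation}

\subsection{Complex embeddings and the two-phase elliptic problem}\label{sec23}
Let $X_0=\gamma+\e\varrho(a_1e_1+a_2e_2)$ with $\gamma$ real. We call $X:\B\to\C^3$ {\it admissible} if $X\circ X_0^{-1}-\mathrm{Id}$ has Lipschitz norm below a small constant, independent of $\e$. Dot products are extended bilinearly, and then \eqref{BS} is holomorphic in $X$.

Extend $X\circ X_0^{-1}-\mathrm{Id}$ to a compactly supported map on $\R^3$ with small Lipschitz norm. This defines a complex metric $g$ on $\R^3$, uniformly close to the Euclidean one. Let $M=\cJ g^{-1}$. For a one-form $m\in L^2(\B)$, the Lax--Milgram lemma gives a unique
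\[
\alpha=m{\bf 1}_\B+d\varphi\in L^2(\R^3)\qquad\text{with}\qquad\div(M\alpha)=0\,.
\]
We set $\Pi m=M\alpha|_\B$. The operator $\Pi$ is symmetric for the bilinear pairing, and it annihilates $dH^1_0(\B)$. For real $X$ it is the Leray projector written in coordinates. By analytic continuation, it therefore does not depend on the extension.

A displacement $\xi$ changes $\beta$ by $dm(\xi)$, where $m(\xi)=-\iota_\xi\beta$. Hence
\begin{equation}\label{DU}
DU[X](\xi\cdot\nabla X)=\big(\cJ^{-1}\Pi m(\xi)\big)\cdot\nabla X+\xi\cdot\nabla U[X]\,.
\end{equation}

\begin{lemma}\label{lem:ell}
Suppose that $X$ is admissible and that the derivatives of $X$ and $q$ of order at most $k+2$ are bounded by a power of $\e^{-1}$. Then $\Pi$ and $[\cR,\Pi]$ have norm at most $\e^{-C}$ on $H^j(\B)$ for $0\le j\le k$. The map $\Xi\mapsto U[X+\Xi]\in H^k(\B)$ is holomorphic and bounded by $\e^{-C}$ on the ball $\|\Xi\|_{H^k}\le\e^C$.
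\end{lemma}

\begin{proof}
Choose the extension to be smooth outside $\B$. The solution operator $F\mapsto\nabla\varphi$ of $\div(M\nabla\varphi)=\div F$ is bounded on $L^2$. Tangential difference quotients, followed by the use of the equation for normal derivatives, bound it on functions which are $H^j$ on each side of $\p\B$. The constant is polynomial in the norms of $M$. This is the two-phase regularity argument of \cite[Section 6]{CS}, and it uses only that $\Re M$ is positive. Commuting a cut-off version of $\cR$ with the equation gives the bound on $[\cR,\Pi]$.

The Cartesian components of $U$ solve such an equation, which expresses $-\Delta u=\curl\omega$. Both $M$ and $F$ are rational functions of $\nabla X$. Since $H^{k-1}$ is an algebra, a Neumann series proves the last claim.
\end{proof}

\section{Approximate solutions of arbitrary order}\label{sec3}

\subsection{The ansatz}
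In this section, functions are holomorphic in a strip around the real $s$-axis, real on that axis, and defined for $\tau$ near $[-\tau_0,T]$. The strip and the interval may be reduced by arbitrarily small amounts, finitely many times. We use two size conventions.
\begin{itemize}
\item $f=O(h)$ means that $f$ and each of its derivatives in $\theta,s,\tau$ is bounded by a constant times $h$.
\item $f=\cO(\e^b)$ means that $|\cZ f|\le\e^{b-\delta}$, for small $\e$, for every $\delta>0$ and every product $\cZ$ of the fields $\p_\tau$, $\p_s$, $\p_\theta$ and $(1-\psi+\e)\p_{a_j}$.
\end{itemize}
Interpolation on boxes of radial size $d+\e$ gives the following principle:
\begin{equation}\label{interp}
\begin{gathered}
\text{if $f=\cO(\e^{-C})$ for some $C$, and $|f|\le\e^{b-\delta}$ for all $\delta>0$,}\\
\text{then $f=\cO(\e^b)$.}
\end{gathered}
\end{equation}

We look for a solution of the form
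\begin{equation}\label{ansatz}
\begin{gathered}
X=\gamma+\e\varrho(a_1e_1+a_2e_2)+\e^2\sum_{j=1}^3\zeta_je_j\,,\qquad \zeta=\tfrac12\varrho\,n\,a+\zeta^\sharp\,,\qquad q=-\p_\psi p\,,\\
\Omega=\e^{-2}L+\e^{-1}\Omega_1\,,\qquad \Omega_1=\Omega^\flat+\e\,(qW+\p_s^{-1}q_t)\,.
\end{gathered}
\end{equation}
Here $\gamma$ has constant speed $L(\tau)$ and $\av{\zeta^\sharp}=0$. The functions $n,p,W$ depend on $(\psi,s,\tau)$, and $\Omega^\flat$ depends on $(\psi,\tau)$. We require $\M p=0$ and $p|_{\psi=1}=0$. The constraint in \eqref{ref} then holds exactly.

A {\it configuration} is a choice of $(\gamma,\zeta^\sharp,n,p,W,\Omega^\flat)$ such that $\gamma-\gamma_0=O(1/\Lambda)$, the other unknowns are $\cO(1)$, and $\e\nabla_a\zeta\to0$ uniformly.

The boundary layer will be measured by the weight
\begin{equation}\label{mu}
\mu(r)=\e+\frac1\Lambda\Big(1+\frac d{\e\Lambda}\Big)^{-3/2}+\frac{\e^{5/4}}{d+\e}\,,\qquad\text{for which}\quad \mu\lesssim\min\Big(\frac1\Lambda,\frac\e d\Big)\,,\quad\int_0^1\mu\,dr\lesssim\e\,.
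\end{equation}

\begin{proposition}\label{prop:app}
There is $\rho_0>0$ such that, for every $N$ and small $\e$, there are $X,q,W,\Omega$ of the form \eqref{ansatz} satisfying \eqref{ref}. They are holomorphic for $|\Im s|<\rho_0$ and $\operatorname{dist}(t,[t_0,t_1])<\e$. On this set, $R$ and $\cJ-J$ are $\cO(\e^N)$, the bounds defining a configuration hold, and
\begin{gather}
\zeta,\ W,\ \Omega_1=O(1)\,,\qquad \e\nabla_a(\zeta,W,\Omega_1),\ \e q,\ J-1=O(\mu)\,,\label{H1}\\
X_r=\e\varrho\,(Je_r+O(\e))\,,\qquad r^{-1}X_\theta=\e\varrho\,(e_\theta+O(\e))\,,\qquad X_s=Le_3+O(\e)\,.\label{H2}
\end{gather}
The constants in $O(\cdot)$ do not depend on $N$. The algebraic relations between $\gamma,L,\varrho$ and the frame hold up to $\cO(\e^N)$.
\end{proposition}

\subsection{Expansion of the Biot--Savart law}
For a curve $\gamma$, let $\bk=\gamma_s\times\gamma_{ss}/|\gamma_s|^3$ and $\cV[\gamma]=\Lambda\bk+Q[\gamma]$, where
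\begin{equation}\label{Q}
Q[\gamma](s)=\frac12\lim_{h\to0}\bigg[\int_{h<|\sigma|<\pi}\frac{\gamma_s(s+\sigma)\times(\gamma(s)-\gamma(s+\sigma))}{|\gamma(s)-\gamma(s+\sigma)|^3}\,d\sigma+\bk\log(h|\gamma_s|)\bigg]+c_*\bk\,.
\end{equation}
The number $c_*$, fixed in the next proof, is a smooth function of the length. The operator $Q$ depends neither on $\e$ nor on the parameterization.

For a planar map $Z$, let
\[
V[Z](a)=\frac1\pi\int_D\frac{(Z(a)-Z(a'))^\perp}{|Z(a)-Z(a')|^2}\,da'\,.
\]
Then $V[\mathrm{Id}]=a^\perp$. Let $V_1$ be the derivative of $V$ at the identity. It commutes with rotations, its values have zero mean over $D$, and $V_1(na)=-na^\perp$ for radial $n$.

\begin{lemma}\label{lem:BS}
For every configuration, in the frame $(e_j)$,
\begin{equation}\label{BSexp}
U[X]=\e^{-1}\varrho^{-1}a^\perp+\cV[\gamma]+G+L\,V_1(\zeta_1,\zeta_2)+L^{-1}p\,e_3+\cO(\e^{1/2})\,.
\end{equation}
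Here $G$ is a polynomial in $a$ whose coefficients are smooth functions of $L$, the curvature and the twist. Its normal part $G_\perp$ is even in $a$ and has zero mean, and $G\cdot e_3$ is radial.

If the configuration is changed by $\cO(\e^b)$ with $b\ge\frac12$, the remainder in \eqref{BSexp} changes by $\cO(\e^{b+1/4})$.
\end{lemma}

\begin{proof}
Write $\sigma=s'-s$ and $\Delta=|\sigma|+\e|a-a'|$. Factors $\e^{-\delta}$ are omitted.

\step{Step 1. Reduction to pointwise bounds.}
The fields $\p_\tau,\p_s,\p_\theta,(1-\psi)\p_{a_j}$ are tangent to $\p\B$. We can therefore apply them to \eqref{BS} by moving $y$ and $y'$ together. Since $|\cZ X(y)-\cZ X(y')|\lesssim\Delta$, every such derivative of $U$ is bounded by $\e^{-2}$. For $r>\frac12$, the equations $\div u=0$ and $\curl u=\omega$ give
\[
U_r=\cO(1)U_\theta+\cO(\e)U_s+\cO(\e^{-1})\,.
\]
By induction, $U=\cO(\e^{-2})$. The same reasoning applies to the planar integrals. By \eqref{interp}, it remains to estimate sizes.

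\step{Step 2. Freezing the cross-section.}
Fix $s$. Let $X^\flat$ be the infinite straight tube tangent to $\gamma$ at $s$, with $\zeta$, $q$ and the frame frozen at $s$. Integration in $s'$ gives
\[
U[X^\flat]=\e^{-1}V[\varrho a+\e(\zeta_1,\zeta_2)]+L^{-1}p\,e_3+\cO(\e)\,.
\]
The axial term is the field of a solenoid, which does not depend on the shape of the cross-section. The error comes from the term $\e^2q\,\p_\theta\zeta_3$.

Replace $(\zeta,q)$ by $(h\zeta,hq)$, $0\le h\le1$. We use $X-X^\flat\lesssim|\sigma|(|\sigma|+\e)$ and $|\zeta(a)-\zeta(a')|\lesssim\min(1,|a-a'|/\e)$. The $h$-derivative of the difference between the integrands of $U[X]$ and $U[X^\flat]$ is then bounded by
\[
\frac{|\sigma|+\e}{\Delta^2}\Big(\frac{\e^2}{\Delta+\e^2}+\frac\e{d'+\e}\Big)+\frac{\e^2}{\Delta^2}\,.
\]
The integral of this bound is $\lesssim\e\Lambda^2$, and the part $|\sigma|>\pi$ of $U[X^\flat]$ is $\cO(\e)$. So we may compute $U[X]-U[X^\flat]$ with $\zeta=0$ and $q=0$.

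\step{Step 3. The circular tube.}
Split the integral at $|\sigma|=\e^{1/2}$. On the outer part, the difference of the integrands is that of the centre line, up to $O(\e\sigma^{-2})$. On the inner part, expand to first order in the curvature and the twist, with a bounded remainder. The total error is $O(\e^{1/2})$.

Integrating the first-order terms in $\sigma$ produces the logarithm in $\cV$ and a function $G$. This function is a combination of integrals over $a'\in D$ of $\log|a-a'|$ and of quadratic polynomials in $(a,a')$ divided by $|a-a'|^2$. Each of these is a polynomial in $a\in D$. Terms odd in $\sigma$ drop out. The curvature then contributes an even normal field, and the twist contributes a radial multiple of $e_3$. By reflection in the osculating plane, the mean of the normal field is a multiple of $\bk$. We absorb it in $c_*$.

\step{Step 4. The planar term.}
By scaling, take $\varrho=1$. Let $Z=a+\e\zeta$ in complex notation; for complex $s$, treat $Z_1\pm iZ_2$ separately. The velocity $V[Z]$ is given by the Cauchy integral $\mathcal C=\pi^{-1}\int(Z-Z')^{-1}da'$. Write $\mathcal C=\bar a+\e\,\mathcal C_1+\e\,\mathcal C_2$, with $\mathcal C_1$ linear in $\zeta$. Absolute values give $\mathcal C_1=\cO(1)$ and $|\mathcal C_2|\lesssim\e/(d+\e)$. The identity $Z_\theta\,\mathcal C_r-Z_r\,\mathcal C_\theta=2ir$ gives
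\[
ia\,\p_r\mathcal C_2-e^{i\theta}\p_\theta\mathcal C_2=\e\zeta_r\,\p_\theta(\mathcal C_1+\mathcal C_2)-\e\zeta_\theta\,\p_r(\mathcal C_1+\mathcal C_2)\,,
\]
so $\p_r\mathcal C_2=\cO(1)$. Integrating from $d=\e^{1/2}$ to the boundary, we find $\mathcal C_2=\cO(\e^{1/2})$. This proves \eqref{BSexp}.

\step{Step 5. Differences.}
Multiply the change of configuration by $h\e^{1/4-b}$, $0\le h\le1$, and reparameterize the curve at constant speed. This is a family of configurations, and the proof above applies with $\p_h$ added to the allowed derivatives. Evaluate at $h=\e^{b-1/4}$.
\end{proof}

\subsection{Three model problems}
The first problem concerns the curve. Let $\mathfrak m[\gamma]$ be the normal part of $\gamma_\tau-\bk-\Lambda^{-1}Q[\gamma]$. Let
\[
\|f\|_{\rho,l}=\max_{j\le l}\,\sup_\tau\sum_\kappa e^{\rho|\kappa|}|\p_\tau^j\hat f_\kappa|\,.
\]
For frame components, $\kappa$ runs over the lattice shifted by the holonomy.

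\begin{lemma}[The curve]\label{lem:curve}
Let $\gamma$ have constant speed, and let $f$ be normal to $\gamma$. Assume that $\|\gamma-\gamma_0\|_{\rho,l+1}+\|f\|_{\rho,l}\lesssim1/\Lambda$. For $\delta\ge(\log\Lambda)^{-3}$ there is a constant-speed curve $\tilde\gamma$, not depending on $l$, with
\begin{align*}
\|\tilde\gamma-\gamma\|_{\rho-\delta,l+1}&\le C_l\delta^{-C_l}\|f\|_{\rho,l}\,,\\
\|\mathfrak m[\tilde\gamma]-\mathfrak m[\gamma]+f\|_{\rho-\delta,l}&\le C_l\delta^{-C_l}\|f\|_{\rho,l}\big(\|f\|_{\rho,l}+\|\mathfrak m[\gamma]\|_{\rho-\delta/8,l}+\e\big)\,.
\end{align*}
\end{lemma}

\begin{proof}
Let $\xi=\xi_1e_1+\xi_2e_2$. The twist and the tangential part of $\gamma_\tau$ are $O(1/\Lambda)$. Hence the normal part of the variation of $\gamma_\tau-\bk$ is
\[
\xi_\tau-L^{-2}\xi_{ss}^\perp+O(1)\xi+O(1/\Lambda)\xi_s\,,
\]
where derivatives act on components.

Now let $\xi=e^{i\kappa s}e_j$. The variation of the integrand of \eqref{Q} has the form
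\[
e^{i\kappa s}|\sigma|^{-3}\big(a_0+a_1e^{i\kappa\sigma}+i\kappa\sigma a_2e^{i\kappa\sigma}\big)\,,
\]
with $a_i(s,\sigma)$ analytic. Setting $\sigma=0$ in the $a_i$ gives
\[
L^{-2}e^{i\kappa s}|\sigma|^{-3}\big(1-e^{i\kappa\sigma}+i\kappa\sigma e^{i\kappa\sigma}\big)\,e_3\times e_j\,.
\]
Its finite part is a real multiple of $e_3\times\xi$. The rest of the Taylor expansion contributes at most $C(1+|\kappa|)\log(2+|\kappa|)$. The terms involving $\bk$ have the same structure.

On the modes $|\kappa|\le\Lambda^2$, the linearization of $\mathfrak m$ is thus the sum of $\p_\tau$, a skew-Hermitian Fourier multiplier, a bounded operator, and a first-order operator with coefficient $\lesssim\delta^{-C}\Lambda^{-1}\log\Lambda\ll\delta$. Solve the equation projected on these modes, with right-hand side $-f$ and zero data at the left endpoint. Let the radius $\rho$ decrease at a speed $c\delta$. This absorbs the first-order term and bounds $\xi$. The equation bounds the $\tau$-derivatives of $\xi$.

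The truncation error carries a factor $e^{-c\delta\Lambda^2}\le\e$. Let $\tilde\gamma$ be $\gamma+\xi$, reparameterized at constant speed. The remaining errors are quadratic, and Cauchy estimates bound them.
\end{proof}

\begin{lemma}[The cross-section]\label{lem:plane}
Let $F=\cO(\e^b)$ be a planar field with $\av F=0$ and $\int_DF\,da=0$. Then $\xi_\theta-V_1\xi=F$ has a solution $\xi=\cO(\e^b)$ with $\av\xi=0$. If $F$ is a polynomial in $a$, so is $\xi$.
\end{lemma}

\begin{proof}
We have $V_1\xi=v[\xi]+\xi^\perp$, where $v[\xi]$ is the planar Leray projection of $-2\xi^\perp{\bf 1}_D$. So the equation reads $\cR\xi-v[\xi]=F$. The operator $v$ preserves polynomials. By Steps 1 and 4 above, it also preserves $\cO(\e^b)$.

Set $\xi=\cR^{-1}(F+h_1+h_2)$, where $h_1=v[\cR^{-1}F]$ and $h_2$ is the gradient of a harmonic function. We need $h_2=v[\cR^{-1}h]$, with $h=h_1+h_2$. As $h$ is divergence-free, the right-hand side is a harmonic gradient. The $j$-th Fourier coefficient of its normal trace is $1/|j|$ times that of $h$. So the equation can be solved mode by mode for $|j|\ge2$.

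For $|j|=1$, the trace of $h_1$ vanishes. Indeed, $\int_DV_1\xi\,da=0$ for all $\xi$ and $\int_DF\,da=0$ together imply $\int_Dh_1\,da=0$.
\end{proof}

The third problem is posed for $Y=(\hat p,\hat n)$ on the half-line $\eta>0$. Let $A(\tau)Y=(L\hat n,-L^{-2}\hat p)$. Fix $\delta>0$, let $\rho(\tau)$ decrease with slope $\delta$, and define
\[
\|f\|_l=\sum_\kappa\sup_\tau e^{\rho(\tau)|\kappa|}\sum_{|\alpha|\le l}\|\cZ^\alpha\hat f_\kappa\|_{L^2(d\eta)}\,,\qquad |Y|_l=\|Y_\eta\|_l+\|Y\|_{l-1}\,,
\]
where now $\cZ\in\{\p_\tau,\p_\eta,\eta\p_\eta\}$.

\begin{lemma}[The layer]\label{lem:layer}
Let $f$ vanish near the initial time. The problem
\[
Y_{\eta\tau}+AY_s=f_s\,,\qquad\hat p|_{\eta=0}=0\,,\qquad \M Y=0\,,
\]
has a solution which vanishes near that time and satisfies $|Y|_l\le C_{l,\delta}\|f\|_l$.

For $l\ge4$, any $Y$ with $\hat p|_{\eta=0}=0$ and any $\tilde Y$ satisfy $\|\hat p\,\tilde Y_\eta\|_l\le C_l|Y|_l|\tilde Y|_l$.
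\end{lemma}

\begin{proof}
Extend $\hat p$ oddly and $\hat n$ evenly, and take Fourier transforms in $\eta$ and $s$. For each pair of frequencies we obtain an ordinary differential equation for $Y_\eta$. Its matrix is skew for the norm $L^{-2}|\hat p_\eta|^2+L|\hat n_\eta|^2$. Integration in $\tau$ against the decreasing weight gains a factor $(\delta|\kappa|)^{-1}$. This bounds $Y_\eta$.

Derivatives are estimated by induction, using
\[
AY_s=f_s-Y_{\eta\tau}\,.
\]
When $\p_\tau$ falls on $A$, this identity turns the commutator into terms of order at most $l$, to which Gronwall's lemma applies. The function $\eta Y_\eta$ solves the same problem with source $Y_{\eta\tau}+(\eta f_\eta)_s$. Derivatives in $\eta$ are obtained by differentiating the equation on $\eta>0$ and integrating in $\tau$. The identity also bounds $\|Y\|_{l-1}$.

For the product, if $|\alpha|<l$ then $\cZ^\alpha\hat p\in H^1\subset L^\infty$. If $|\alpha|=l$, then $(1+\eta)^{-1}\cZ^\alpha\hat p\in L^2$ by Hardy's inequality, while $(1+\eta)\tilde Y_\eta\in L^\infty$.
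\end{proof}

If $|Y|_l$ is bounded for every $l$, Sobolev's inequality gives
\begin{equation}\label{decay}
|\cZ^\alpha Y|\lesssim(1+\eta)^{-1/2}\,,\qquad|\cZ^\alpha Y_\eta|\lesssim(1+\eta)^{-3/2}\,.
\end{equation}

\subsection{Proof of Proposition \ref{prop:app}}
\step{Step 1. The equations.}
Let $g=(\cV[\gamma]+G-\gamma_t)\cdot e_3$, which is radial and $O(1)$. Define the following errors.
\begin{itemize}
\item $E_1$ is the mean over $D$ of the normal part of $R$.
\item $E_2=R-\av R-E_1$.
\item $E_3$ and $E_4$ are the coefficients of $e_3$ and $\varrho a^\perp$ in $\av R$.
\item $E_5=(1-\M)\big(J_t+(WJ)_s\big)$, and $E_6=\M\,(\e\psi)^{-1}\int_0^\psi(J-1)\,d\psi$.
\end{itemize}
The determinant $\cJ$ is linear in the radial derivative of $X$. Expanding it, we get $J=1+\e\p_\psi(\psi n)+\cO(\e^2)$, up to a term $\e^2(d+\e)^{-1}\cO(1)$. Together with Lemma \ref{lem:BS}, this gives
\begin{equation}\label{Es}
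\begin{aligned}
E_1&\approx\Lambda\,\mathfrak m[\gamma]\,,&E_4&\approx\Omega_1+Ln\,,\\
E_2&\approx L\big(\zeta^\sharp_\theta-V_1(\zeta^\sharp_1,\zeta^\sharp_2)\big)-G_\perp\,,\qquad&E_5&\approx(1-\M)\big[\e\p_t\p_\psi(\psi n)+\big(W+\e W\p_\psi(\psi n)\big)_s\big]\,,\\
E_3&\approx LW-L^{-1}p-g\,,&E_6&\approx\M n\,.
\end{aligned}
\end{equation}
Here $\approx$ means equality up to a remainder with the two properties stated in Lemma \ref{lem:BS}.

It suffices to make all the $E_j$ equal to $\cO(\e^{N})$. Indeed, $\M J_t=\e\p_t\p_\psi(\psi E_6)$. Integrating \eqref{vol} over the disc of radius $r$ then shows that the radial part of $\av R$ is $\cO(\e^N)$ plus $\e$ times a linear expression in $R$ and $R_s$ which preserves the classes $\cO$. Iterating, $R=\cO(\e^N)$.

Set $\eta=(1-\psi)/(\e\Lambda)$. Then $\e\p_\psi=-\Lambda^{-1}\p_\eta$ and $\e\p_t\p_\psi=-\p_\eta\p_\tau$. Up to the remainders, the pair $(\p_sE_4,-E_5)$ is the part with zero $s$-mean of
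\begin{equation}\label{layer}
\p_\eta\p_\tau(p,\psi n)+\p_s(Ln,-W)+\Lambda^{-1}\p_s\big(W\p_\eta(p,\psi n)\big)\,.
\end{equation}

\step{Step 2. The leading order.}
We have $\mathfrak m[\gamma_0]=O(1/\Lambda)$. Apply Lemma \ref{lem:curve} with $f=\mathfrak m[\gamma]$ and $\delta=cj^{-2}$ at the $j$-th step. This Newton iteration converges quadratically down to the level $\e$. After $O(\log\Lambda)$ steps we obtain $\gamma=\gamma_0+O(1/\Lambda)$ with $\mathfrak m[\gamma]=O(\e)$.

By Lemma \ref{lem:plane}, a polynomial $\zeta^\sharp=O(1)$ cancels the displayed part of $E_2$.

Next, solve on the half-line
\[
Y_{\eta\tau}+AY_s+\Lambda^{-1}\p_s(\hat WY_\eta)=0\,,\qquad\hat W=L^{-1}\M g|_{\psi=1}+L^{-2}\hat p\,,\qquad\hat p|_{\eta=0}=L(g-\M g)|_{\psi=1}\,.
\]
To do so, multiply the boundary value by a cutoff which vanishes near the initial time and equals one slightly later. Lift it with $e^{-\eta}$. Lemma \ref{lem:layer} and the factor $\Lambda^{-1}$ then make the problem a contraction. The solution satisfies \eqref{decay}, with $\M Y=0$.

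Let $\chi(\psi)$ be a cutoff equal to one near $\psi=1$ and zero for $\psi<\frac12$. Set
\[
p=\chi\hat p-L(g-\M g)\,,\qquad W=L^{-1}\M g+L^{-2}\chi\hat p\,,\qquad n=\chi\hat n\,,\qquad\Omega^\flat=-\e\M(qW)\,.
\]
The displayed parts of $E_3$, $\M E_4$ and $E_6$ vanish. The expression \eqref{layer} is $\cO(\e)$, because $\p_\eta$ of a smooth function of $\psi$ is $\cO(\e)$, and so is $(1-\psi)\p_\eta Y$. Hence all the $E_j$ are $\cO(\e^{1/2})$.

\step{Step 3. Improving the order.}
Suppose that all the $E_j$ are $\cO(\e^b)$, $b\ge\frac12$, and that the configuration is within $\cO(\e^{1/2})$ of that of Step 2. We make three corrections of size $\cO(\e^b)$.

(i) Change $\gamma$ by Lemma \ref{lem:curve} with $f=E_1/\Lambda$. Then $E_1=\cO(\e^{b+1/4})$, and the other errors remain $\cO(\e^b)$.

(ii) Change $\zeta^\sharp$ by Lemma \ref{lem:plane}, and by $\p_\theta^{-1}$ for its third component, so as to cancel $E_2$. By \eqref{Es}, the other errors change only by $\cO(\e^{b+1/4})$.

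(iii) Choose the change of $W$ to be $\delta W=L^{-2}\delta p-L^{-1}E_3$. Use $\M\delta n$ to cancel $E_6$, and finally use $\delta\Omega^\flat$ to cancel $\M E_4$. For the part $\delta Y$ of $(\delta p,\delta n)$ with zero $s$-mean, we must solve the linearization of \eqref{layer} with a source $f_s$, where $f=\cO(\e^b)$ and $\M f=0$. We may linearize at the configuration of Step 2, at a cost $\cO(\e^{b+1/2})$.

As a first guess for $\delta Y$ take $A^{-1}f$, subtracting from its first component $e^{-\eta}$ times the boundary value. Every term of the linearization other than $A\,\delta Y_s$ contains a derivative in $\eta$. The new source is therefore $\tilde f_s$, with $\tilde f=(1+\eta)^{-1}\cO(\e^b)$. Thus $\|\chi\tilde f\|_l\le\e^{b-\delta}$ for all $l$ and $\delta$.

After a cutoff in time, Lemma \ref{lem:layer} and a Neumann series solve the linearized half-line problem with source $\p_s(\chi\tilde f)$. Multiply the solution by $\chi$ and add it to the first guess. As in Step 2, the resulting error is $\cO(\e^{b+1})$.

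The corrections in (iii) do not enter the displayed parts of $E_1$ and $E_2$. So all errors are now $\cO(\e^{b+1/4})$, and finitely many rounds give $R=\cO(\e^N)$ for any prescribed $N$.

\step{Step 4. The bounds \eqref{H1} and \eqref{H2}.}
The total correction is $\cO(\e^{1/2})$, and $\Omega_1=-Ln+\cO(\e^{1/2})$. So \eqref{H1} follows from \eqref{decay}, with constants determined by Step 2. By \eqref{vol},
\[
\Omega\,\p_\theta\cJ=-\cJ_t-(W\cJ)_s+\cO(\e^{N-2})\,.
\]
Since $\Omega\sim\e^{-2}$, iterating this identity gives $\cJ-J=\cO(\e^N)$.

In \eqref{H2}, only $X_r$ for $r>\frac12$ needs proof. Write $X_r=\e(h_1e_r+h_2e_\theta+h_3e_3)$. The value of $\cJ$ gives $h_1=\varrho J+O(\e)$. The identity $\curl u=\omega$ says that
\[
U_r\cdot X_\theta-U_\theta\cdot X_r=2r\,,\qquad U_r\cdot X_s-U_s\cdot X_r=-2rq\,.
\]
Substitute $U=X_t+\Omega X_\theta+WX_s-R$. The first identity shows that $\p_\theta h_2+2h_1$ is independent of $\theta$ up to $O(\e)$. The second, multiplied by $\e$, shows the same for $\p_\theta h_3$. Since $\av{h_2}=\av{h_3}=0$, we get $h_2,h_3=O(\e)$.

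\step{Step 5. Analyticity in time.}
Cut off all unknowns, together with $L$, $\varrho$ and the frame, outside a neighborhood of $[-\tau_0,T]$. Convolve them in $\tau$ with a kernel whose Fourier transform is smooth, equal to one near zero, and supported in $[-\e^{-1/2},\e^{-1/2}]$. Define $\Omega$ again by \eqref{ansatz}.

The new functions are entire in $\tau$. On the real interval they differ from the old ones by $\cO(\e^{N'})$ for every $N'$. At distance $\e\Lambda$ from it, they are given to the same accuracy by finite Taylor expansions. So all the estimates persist. \qed

\section{Estimates for the linearized problem}\label{sec4}

\subsection{The linear equation}
Fix the approximate solution of Proposition \ref{prop:app} with $N$ large, and decrease $\rho_0$ if necessary, with $\rho_0<\frac12$. For real $t$ and $w\in\C^2$ with $|w|=\max|w_j|<\rho_0$, we evaluate all background quantities at $(s+w_1,\,t+\e w_2)$. The resulting embeddings are admissible. Set
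\begin{equation}\label{LL}
\cL\xi=\xi_t+[\bu,\xi]-v[\xi]\,,\qquad v[\xi]=J^{-1}\Pi m(\xi)\,.
\end{equation}
By \eqref{DU}, for $\Xi=\xi\cdot\nabla X$,
\begin{equation}\label{linid}
\cL\xi=(\nabla X)^{-1}\big(\Xi_t+\bu\cdot\nabla\Xi-DU[X]\Xi\big)+(\text{an operator of norm at most }\e^{N-C})\,\xi\,,
\end{equation}
in $H^j(\B)$ for $0\le j\le k$. Since $\beta$ is transported by $\bu$,
\begin{equation}\label{meq}
(\p_t+\cA)\,m(\xi)=m(\cL\xi)\,,\qquad\text{where}\quad\cA=L_\bu+\cK\Pi\,,\quad\cK V=J^{-1}\iota_V\beta\,.
\end{equation}
We regard $\cA$ as an operator on the space $H$ of $L^2$ one-forms on $\B$ modulo $dH^1_0(\B)$. The quotient norm $\|\cdot\|$ is taken in the coordinates $(a,s/\e)$.

Define
\[
\lambda=\frac{\rho_0}{4(t_1-t_0)}\sim\Lambda\,,\qquad \cW_\rho=\{(t,w):t_0\le t\le t_1,\ |w|<\rho-\lambda(t-t_0)\}\,,\qquad \dd=\p_t-\e^{-1}\p_{w_2}\,,
\]
for $\rho_0/2\le\rho\le\rho_0$. A function on $\cW_\rho$ is called {\it covariant} if it is holomorphic in $w$ and $\p_{w_1}=\p_s$ on it. Background quantities are covariant, and $\dd$ annihilates them.

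\begin{proposition}\label{prop:lin}
Let $m$ be covariant on $\cW_\rho$, with $m|_{t=t_0}=0$, and with $m$, $\cR m$ and $m_t$ continuous in $H$. If $\|(\p_t+\cA)m\|+\|\dd m\|\le F$ on $\cW_\rho$, then $\|m\|\le\e^{-C}\delta^{-1}F$ on $\cW_{\rho-\delta}$. The exponent $C$ does not depend on $N$.
\end{proposition}

In the rest of this section we use the scale of the core. Lengths are measured in units of $\e$ and time in units of $\e^2$, and $z=s/\e$. Then
\[
\bu=L\p_\theta+\e\bu_1\,,\qquad\bu_1=\Omega_1\p_\theta+W\p_z\,,\qquad\beta=2r\,dr\wedge(d\theta-\e q\,dz)\,.
\]
On background quantities, $\p_z$ gains a factor $\e$ and $\p_t$ gains a factor $\e^2\Lambda$.

We take $L$ and $\varrho$ at the real time $t$, which changes them by $O(\e)$. At each fixed time, a dilation of space and of $z$ reduces to $L=\varrho=1$, and we write the estimates for that case. The error term in \eqref{linid} is negligible in all that follows. We put
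\[
\|m\|_1=\|\cR m\|+\|\p_zm\|+\e\|m\|\,.
\]

\subsection{Comparison with a straight tube}
Extend $\B$ to the flat manifold $r<\infty$, with the same identification in $z$. Let $M_1=\operatorname{diag}(J^{-1},J,J)$ in the orthonormal polar frame on $\B$, and $M_1=\mathrm{Id}$ outside. Define $\Pi_1$ from $M_1$ as in Section \ref{sec23}, and let $\cA_1=L_\bu+\cK\Pi_1$. The operator $\cA_1$ commutes with rotations.

\begin{lemma}\label{lem:comp}
The form $\alpha=m{\bf 1}_\B+d\varphi$ associated with $M_1$ satisfies $\|\alpha\|_{L^2}\simeq\|m\|$. Moreover, $\|(\Pi-\Pi_1)m\|_{L^2(\B)}\lesssim\e\|m\|$.
\end{lemma}

\begin{proof}
Clearly $\|\alpha\|_{L^2}\lesssim\|m\|$. Conversely, extend $\varphi$ from $1<r<2$ into $\B$ by reflection, interpolating near the axis to its cross-sectional mean. This gives a representative of $m$ with norm $\lesssim\|\alpha\|_{L^2}$.

For the second claim, extend $X$ by \eqref{ansatz} to $r\le c/\e$, with $\zeta$ continued from its boundary values and cut off. By \eqref{H2}, $M-M_1=O(\e(1+r))$ there. Let $\alpha=m+d\varphi$ correspond to $M$, and let $\tilde\alpha=\tilde m+d\tilde\varphi$ correspond to $M_1$. With $\chi$ a cutoff at $r\sim c/\e$,
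\[
\int_\B(\Pi m\cdot\tilde m-m\cdot\Pi_1\tilde m)=\int\chi\,(M-M_1)\alpha\cdot\tilde\alpha+\int(\tilde\varphi M\alpha-\varphi M_1\tilde\alpha)\cdot d\chi\,.
\]
Constants may be subtracted from $\varphi$ and $\tilde\varphi$ in the last integral. By Poincar\'e's inequality on the support of $d\chi$, both integrals are bounded by $\e\|\varpi^{1/2}\alpha\|_{L^2}\|\varpi^{1/2}\tilde\alpha\|_{L^2}$, where $\varpi=\min(1+r,1/\e)$.

The weight $\varpi$ is in $A_2$ uniformly, because the curve has codimension two. So the Euclidean Leray projector is bounded on $L^2(\varpi)$ \cite[Chapter V]{St}. On the straight manifold, apply the planar result to each Fourier mode in $z$. Since $M$ and $M_1$ are close to the Euclidean coefficients, a Neumann series gives $\|\varpi^{1/2}\alpha\|_{L^2}\lesssim\|m\|$, and likewise for $\tilde\alpha$.
\end{proof}

Let $\cA_0$ be the operator for Rankine's vortex, that is, for $J=1$, $q=0$ and $\bu_1=0$. Let $\alpha^0$ be the Euclidean projection of $m$. Since $\cA_0=\cR+2e_3\times\alpha^0$, this operator is skew for the form $E_0(m,m)=\int|\alpha^0|^2$. This is the neutrality of Kelvin's waves.

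\begin{lemma}\label{lem:fast}
If $\av m=0$, then
\[
\|m\|+\|\cR m\|\lesssim\|\cA_0m\|+\|\p_zm\|+\Big\|\int_Dm_\perp\,da\Big\|_{L^2(dz)}\,.
\]
\end{lemma}

\begin{proof}
Take the representative of $m$ that is divergence-free in $\B$. For the Fourier mode $\kappa$ in $z$, the symbol of the Leray projector differs from its value at $\kappa=0$ by $O(|\kappa|/(|\kappa|+|\xi|))$, where $\xi$ is the planar frequency. For data supported in $D$, the operators on $L^2(D)$ therefore differ by $O(|\kappa|)$. The same is true of the Dirichlet projection which selects the representative. So we may work at $\kappa=0$.

There, a divergence-free field in $D$ splits into its axial component, a planar field tangent to $\p D$, and a harmonic gradient. On the angular harmonic $j\ne0$, the operator $\cA_0$ acts on the first two parts as $ij$ and on the third as $i(j-\operatorname{sgn}j)$. Its kernel consists of the constant planar fields.
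\end{proof}

\subsection{An energy adapted to the layer}
The layer changes the vorticity by a relative amount $1/\Lambda$, which is far too large to be treated by Gronwall's lemma. We remove its effect by modifying the energy.

\begin{lemma}\label{lem:E}
There is a Hermitian form $E=E_{t,w}$ on $H$, with $E(m,m)\simeq\|m\|^2$, which has the following properties.
\begin{itemize}
\item[\rm(a)] $|(\p_tE)(m,m)|\lesssim\e^2\Lambda\|m\|^2$ and $|\Re E(\cA_1m,m)|\lesssim\e\|m\|\,\|m\|_1$.
\item[\rm(b)] Suppose that $m=m^0+m^1$ and $|m^1|\le\mu\Sigma(z)$. Suppose that the Euclidean projection $\alpha^0$ of $m^0$, and its radial derivative on each side of $r=1$, are bounded by $\Sigma(z)$ for $r\le2$. Assume the same of $\tilde m$, with $\tilde\Sigma$. Then
\[
|E(m,\tilde m)-E_0(m^0,\tilde m^0)|\lesssim\e\|\Sigma\|_{L^2}\|\tilde\Sigma\|_{L^2}\,.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Extend $\bu_1$ by its boundary values, cut off at $r=2$. Set $\mu=\e$ and $\beta=0$ for $r>1$. Freeze the coefficients in time and let $\dot m=-\cA_1m$. A prime will denote $\p_t+\cR$. The form $\alpha$ of Lemma \ref{lem:comp} and $V=M_1\alpha$ satisfy
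\begin{equation}\label{alphaeq}
\alpha'+\e L_{\bu_1}\alpha+\cK V+dP=0\,,\qquad\div V=0\,.
\end{equation}
Write the polar components of $V$ as $(A_0,JA)$ with $A=(A_1,A_2)$, so that $\alpha=(JA_0,A)$. Let $\bc=(2,-2\e rq)$ and $\bc^0=(2,0)$ in $\B$, both zero outside. Let $\nabla_T=(r^{-1}\p_\theta,\p_z)$.

We write $\mathsf F$ for any term with $L^2$ norm $\lesssim\|m\|_1$. We write $\vartheta$ for any function of $(r,z)$ which is $O(\mu)$. With $\p_r\bu_1$ standing for $(r\p_r\Omega_1,\p_rW)$, equation \eqref{alphaeq} reads
\begin{equation}\label{comps}
A'+J^{-1}\bc A_0+\nabla_TP=\e\mathsf F\,,\qquad JA_0'+(\e\p_r\bu_1-\bc)\cdot A+P_r=\e\mathsf F\,.
\end{equation}

\step{Step 1. Preliminary bounds.}
We claim that
\begin{equation}\label{prelim}
\|\alpha'\|_{L^2}+\|A_0\|_{L^2(r<2)}+\|\cR\,dP\|_{L^2}+\|\p_z\,dP\|_{L^2}\lesssim\|m\|_1\,.
\end{equation}
For nonzero angular harmonics, the first two bounds follow from $\|m\|\le\|\cR m\|$. For the zero harmonic, $rA_0=-\p_z\int_0^rJA_2\,r\,dr$. Also, a radial form is equivalent to a $z$-derivative:
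\begin{equation}\label{radial}
h(r,z)\,dr\equiv\p_z\Big(\int_r^1h\,dr\Big)dz\qquad\text{in }H\,.
\end{equation}
These two facts bound $A_0$ and $m'=-\e L_{\bu_1}m-\cK V$.

The field $\tilde V=V'+\e([\bu_1,V]+V\div\bu_1)$ is divergence-free. By \eqref{alphaeq}, it equals $-M_1dP$ plus a bounded, rotation-invariant matrix applied to $\alpha$. Differentiating the equation $\div\tilde V=0$ in $\theta$ and $z$ completes the proof of \eqref{prelim}. The same equation bounds $\p_r\tilde V^r$ by $\|m\|_1$ for $\frac12<r<1$. Note that $\tilde V^r=A_0'+\e\mathsf F$.

\step{Step 2. The basic identity.}
Pair \eqref{comps} with $\bar V$ and take real parts. The pressure drops out, and so do the terms of Rankine's vortex. This leaves
\begin{equation}\label{basic}
\frac12\frac d{dt}\int\big(|A_0|^2+|A|^2\big)=\Re\sum\int\vartheta\,\mathsf G\,\bar A_j+O(\e\|m\|\,\|m\|_1)\,,
\end{equation}
a finite sum in which $j\in\{0,1,2\}$ and $\mathsf G\in\{A_0,A_0',A_1',A_2'\}$.

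Outside $\frac34<r<1$ we have $\vartheta=O(\e)$, and \eqref{prelim} puts these regions into the error. So we may multiply the unknowns by a cutoff supported in $r>\frac12$, which we do not display.

\step{Step 3. Good unknowns.}
Call $Y$ {\it good} if $\|Y\|_{L^2}\lesssim\|m\|$ and
\[
Y'=\mathsf G_Y+\e\mathsf F\,,\qquad\|\mathsf G_Y\|_{L^2}+\|\p_r\mathsf G_Y\|_{L^2}\lesssim\|m\|_1\qquad\text{on }\tfrac12<r<1\,.
\]
By Step 1, $A_0$ is good. Define, by reflection across $r=1$,
\[
Y_*=-\frac J{2r}\big(rA_1(r)-(2-r)A_1(2-r)\big)\,,\qquad \mathsf D=\frac1{2r}\p_\theta\big(P(r)-P(2-r)\big)\,.
\]
Then $Y_*'=A_0+J\mathsf D+\e\mathsf F$ by \eqref{comps}. Since $\mathsf D$ vanishes at $r=1$ and $\mu\lesssim\e/d$, Hardy's inequality gives $\vartheta\mathsf D=\e\mathsf F$. Hence $Y_*$ is good, and
\[
\vartheta A_0=\vartheta Y_*'+\e\mathsf F\,.
\]
The vector $Y=A+(J^{-1}\bc-\bc^0)Y_*$ is also good, because $Y'=-\bc^0A_0-\nabla_TP+\e\mathsf F$.

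Substituting $A=Y+\vartheta Y_*$, we turn the sum in \eqref{basic} into a sum of integrals $\int\vartheta Y'\bar Z$, with $Y$ and $Z$ good.

\step{Step 4. Each such integral is a time derivative.}
Absorb the factor $r$ of the measure into $\vartheta$. Let $\hat\vartheta=-\int_r^1\vartheta\,dr$. It is $O(\e)$ by \eqref{mu}, and it vanishes at $r=1$. Let $S$ be the average over $(r-h,r)$, where $h=C_1\e$. Define
\[
\mathcal C(Y,Z)=\int\vartheta\,Y\,\overline{(1-S)Z}-\int\hat\vartheta\,Y\,\p_r\overline{SZ}\,.
\]
Then $|\mathcal C|\lesssim(\Lambda^{-1}+C_1^{-1})\|m\|^2$.

Work modulo $O(\e\|m\|\,\|m\|_1)$. Since $(1-S)Z'=\e\mathsf F$, the derivative of the first term of $\mathcal C$ is $\int\vartheta Y'\,\overline{(1-S)Z}$. The operator $\hat\vartheta\,\p_rS$ is bounded on $L^2$, and it maps $Z'$ to $\e\mathsf F$. So the derivative of the second term is
\[
-\int\hat\vartheta\,\mathsf G_Y\,\p_r\overline{SZ}=\int(\vartheta\,\mathsf G_Y+\hat\vartheta\,\p_r\mathsf G_Y)\,\overline{SZ}=\int\vartheta\,Y'\,\overline{SZ}\,.
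\]
Therefore $\dot{\mathcal C}=\int\vartheta Y'\bar Z$, modulo the same error.

Fix $C_1$ large and set $E(m,m)=\int(|A_0|^2+|A|^2)-2\Re\sum\mathcal C$. This proves the second bound in (a). The first holds because $\p_t$ gains $\e^2\Lambda$ on all coefficients.

\step{Step 5. Proof of (b).}
Normalize $\Sigma$ and $\tilde\Sigma$ in $L^2$. Since $\int\mu^2dr\lesssim\e$, we have $\|\alpha-\alpha^0\|_{L^2}\lesssim\e^{1/2}$. The difference between $(A_0,A)$ and $\alpha^0$ is $m^1+d\varphi-(J-1)A_0e_r$. Its pairing with the divergence-free form $\tilde\alpha^0$ is $O(\e)$, because $\int\mu\,dr\lesssim\e$. This handles the first part of $E$.

Each good unknown is a function which, with its radial derivative, is bounded by $C\Sigma$, plus a term of norm $O(\e^{1/2})$. Hence $\vartheta Y$, $(1-S)Z$ and $\hat\vartheta\,\p_rSZ$ all have norm $O(\e^{1/2})$. The only remaining term is the second integral in $\mathcal C$, with $Y$ replaced by its regular part. An integration by parts bounds it by $O(\e)$.
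\end{proof}

Let $\mathcal Q(m,\tilde m)=E(\cA m,\tilde m)+E(m,\cA\tilde m)$. Bound the product in (a) by $\e(\nu\|m\|^2+\nu^{-1}\|m\|_1^2)$, polarize, and optimize in $\nu>0$. With Lemma \ref{lem:comp}, this gives
\begin{equation}\label{QQ}
|\mathcal Q(m,\tilde m)|\lesssim\e\big(\|m\|\,\|\tilde m\|+\|m\|\,\|\tilde m\|_1+\|m\|_1\|\tilde m\|\big)\,.
\end{equation}
This alone would allow growth like $\exp(C/(\e\Lambda))$. We now improve it for the slow waves.

\subsection{Bending waves}
For a Cartesian field $\Xi$, write $\xi_\Xi=(\nabla X)^{-1}\Xi$ and $m_\Xi=m(\xi_\Xi)$. A {\it bending displacement} is a field $b=b_1(z)e_1+b_2(z)e_2$. We write $\p_zb$ for the derivative of its components, and $B$ for its Cartesian derivative. We put $\|b\|_1=\|\p_zb\|+\e\|b\|$, with norms in $L^2(dz)$. Thus
\[
B_\perp=\p_zb+O(\e/\Lambda)\,b\,,\qquad B\cdot e_3=O(\e)\,b\,.
\]

Let $Z_1,Z_2$ be the columns of the adjugate matrix of the planar map $a+\e(\zeta_1,\zeta_2)$. They are tangent to the discs $z=\text{const}$ and divergence-free on each of them. By \eqref{H2}, $Z_j/J=\xi_{e_j}+O(\e)$. So
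\[
I(m)(z)=\Big(\int_Dm(Z_j)\,da\Big)_{j=1,2}
\]
is well defined and bounded on $H$. It is the impulse per unit length, and
\begin{equation}\label{Iprop}
I(m_\Xi)=2\int_D\Xi\times e_3\,da+O\Big(\int_D\mu|\Xi|\,da\Big)\,,\qquad\|I(\av m)\|\lesssim\e\|m\|\,.
\end{equation}

\begin{lemma}\label{lem:bend}
Let $b$ be a bending displacement whose components do not depend on time.
\begin{itemize}
\item[\rm(a)] $\|\cL\xi_b\|_{L^2}\lesssim\|b\|_1$ and $\|I(\cA m_b)\|\lesssim\Lambda(\|\p_z^2b\|+\e\|b\|_1)$.
\item[\rm(b)] $\av{(\p_t+\cA)m_b}=\p_zS_1+\e S_0$ in $H$, where $S_0,S_1$ are linear in $b$ and $\|S_j\|\lesssim\e\Lambda\|b\|_1$.
\item[\rm(c)] If the frequencies of $b$ lie in $[-1,1]$, then $|\mathcal Q(m_b,m_b)|\lesssim\e\|b\|\,(\|\p_zb\|+\e\Lambda\|b\|)$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{linid},
\begin{equation}\label{Lb}
\cL\xi_b=(\nabla X)^{-1}\big(O(\e^2\Lambda)\,b+\e WB-DU[X]b\big)\,.
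\end{equation}

\step{Step 1. The kernel.}
Let $K(x)=x/(2\pi|x|^3)$ and $\Theta=X_z+\e qX_\theta$. In this step a prime denotes evaluation at $y'$. We have
\[
DU[X]b=\int B'\times K(X-X')+\Theta'\times\big((b-b')\cdot\nabla K\big)(X-X')\,dy'\,,\qquad b-b'=\int_{z'}^zB\,.
\]
Let $\cU B$ be the same expression for the straight circular tube with $q=0$, acting on the frame components of $B$. It is a convolution in $z$ which commutes with rotations. Uniformly in $a$, its kernel is dominated by an integrable function which is $O(\sigma^{-2})$, where $\sigma=z'-z$.

The component $B\cdot e_3$ contributes an exact derivative in $z'$, and so drops out of $\cU B$. Hence $\av{\cU B}=0$. The kernel of the normal part of $\cU B$ is odd in $\sigma$. Its symbol is therefore bounded by $C|\kappa|\log(2+1/|\kappa|)\lesssim\Lambda(|\kappa|+\e)$.

We claim that, in $L^2(\B)$,
\begin{equation}\label{kernel}
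DU[X]b=\cU B+O(\e\Lambda\|b\|_1)\,,\qquad(DU[X]b)_\perp=(\cU\p_zb)_\perp+O\big(\e\|\p_zb\|+\e^2\Lambda\|b\|\big)\,.
\end{equation}
For $|\sigma|\le1$, \eqref{H1} shows that the two integrands differ by at most an average of $|B|$ times
\[
|y-y'|^{-2}\big(\e+\mu(r')\big)+|y-y'|^{-3}\Big|\int_r^{r'}\mu\Big|\,.
\]
The integral of this over $y'$ is bounded by $\e+\int\mu(r')\big|\log|r-r'|\big|\,dr'$, whose $L^2$ norm is $O(\e)$.

For $1\le|\sigma|\le\pi/\e$, use the frame at $z$. In that frame,
\begin{gather*}
X-X'=(a-a')-\sigma e_3+O(\e\sigma^2)_\perp+O(\e|\sigma|+\e^2|\sigma|^3)\,,\\
\Theta'=e_3+O(\e\sigma)_\perp+O(\mu(r')+\e^2\sigma^2)\,,\\
e_j'=e_j+O(\e\sigma)e_3+O(\e|\sigma|/\Lambda+\e^2\sigma^2)\qquad(j=1,2)\,.
\end{gather*}
After integration in $a'$, the integrands thus differ by $O(\e/|\sigma|)$ times an average of $|B|$. This gives the first estimate in \eqref{kernel}. The tail $|\sigma|>\pi/\e$ of $\cU$ contributes $O(\e\|B\|)$.

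Consider now the terms that are linear in $B_\perp$, of first order in the curvature, and of size $\e/|\sigma|$. Each is a cross product of two normal vectors, and so is parallel to $e_3$. In the normal part, the coefficient of $B_\perp$ is therefore
\[
O\big(\e\sigma^{-2}+\e/(\Lambda|\sigma|)+\e^2\big)\,,
\]
which has integral $O(\e)$. The component $B\cdot e_3=O(\e)b$ contributes $O(\e^2\Lambda\|b\|)$. Finally, the symbol bound allows us to replace $B_\perp$ by $\p_zb$. This proves \eqref{kernel}.

Part (a) follows from \eqref{Lb}, \eqref{kernel}, \eqref{Iprop} and the symbol bound.

\step{Step 2. Proof of (b).}
Let $\mathsf f=\av{\cL\xi_b}$ and $v=\av{v[\xi_b]}$. By \eqref{H2}, \eqref{Lb} and \eqref{kernel}, we have $\av{\xi_b}=O(\e)\,b$ and $\|\mathsf f\|_{L^2}\lesssim\e\Lambda\|b\|_1$. Since $\bu$ commutes with rotations,
\begin{align*}
v^z&=(\p_t+\e W\p_z-\e W_z)\av{\xi_b}^z-\e W_r\av{\xi_b}^r-\mathsf f^z\,,\\
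\mathsf f^r&=(\p_t+\e W\p_z)\av{\xi_b}^r-v^r\,,\qquad rJv^r=-\p_z\int_0^rJv^z\,r\,dr\,.
\end{align*}
The term $\e W_r\av{\xi_b}^r$ is $O(\e\mu)b$, so its radial integral is $O(\e^2)b$. Hence $\mathsf f^r$ has the form $\p_zS_1+\e S_0$, with the stated bounds. The other components of $\mathsf f$ contribute a radial form to $m(\mathsf f)$, and \eqref{radial} applies to it.

\step{Step 3. Proof of (c).}
By \eqref{H2}, $m_{he_3}=O(\mu|h|)$ for any function $h$, and $\mu\lesssim1/\Lambda$. So \eqref{Lb} and \eqref{kernel} give
\[
\cA m_b=-m_\Xi+O\big(\e\|\p_zb\|+\e^2\Lambda\|b\|\big)\,,\qquad\Xi=(\cU\p_zb)_\perp+(\cU B\cdot e_3)\,e_3\,.
\]
Let $m^0$ and $\tilde m^0$ be the forms of Rankine's vortex for the displacements $b$ and $\cU\p_zb$. Then $\tilde m^0=-\cA_0m^0$, so $\Re E_0(m^0,\tilde m^0)=0$.

For frequencies $|\kappa|\le1$, these forms and their projections are uniformly smooth on each side of $r=1$. Indeed, they solve the constant-coefficient transmission problem for the first angular harmonic. Hence $m_b$ and $m_\Xi$ satisfy the hypotheses of Lemma \ref{lem:E}(b), with $\|\Sigma\|\lesssim\|b\|$ and $\|\tilde\Sigma\|\lesssim\|b\|_1$. This proves (c).
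\end{proof}

\subsection{Proof of Proposition \ref{prop:lin}}
Let $\chi(D_z)$ be a Fourier cutoff to $[-1,1]$ which equals one near zero. Define a bending displacement $b$ and a remainder $m'$ by
\[
2\pi\,b\times e_3=\chi(D_z)I(m)\,,\qquad m=m_b+m'\,.
\]
Both are covariant. Set
\[
x=E(m,m)^{1/2}\,,\qquad y=E(\av{m'},\av{m'})^{1/2}\,,\qquad\delta=\min\big(\rho-\lambda(t-t_0)-|w|,\ 1/\Lambda\big)\,,
\]
where $\delta$ is computed in the original time. Let $x^*$ and $y^*$ be the suprema of $x$ and $y$ over the polydisc of radius $\delta/2$ around $w$.

On covariant quantities, Cauchy's estimate allows us to replace $\p_z$ by $\e/\delta$. Since $\dd m$ is bounded by $F$, the same is true of $\p_t$ acting on $m$. We use this on a fixed number of nested polydiscs. We omit terms bounded by $\e^{-C}\delta^{-1}F$ until Step 5. In particular,
\[
\|\cA m\|+\|\p_zm\|+\e\|m\|\lesssim(\e/\delta)\,x^*\,.
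\]

\step{Step 1. The fast part.}
By \eqref{Iprop}, $\|I(m')\|\lesssim\|\p_zm\|+\e\|m\|$. Let $m''=m'-\av{m'}$. The functional $I$ differs from the plain integral over $D$ by $O(\e^{1/2})$ in norm. Hence
\[
\Big\|\int_Dm''_\perp\,da\Big\|\lesssim\|\p_zm\|+\e\|m\|+\e^{1/2}\|m''\|\,.
\]
Also $\|(\cA_1-\cA_0)m''\|\lesssim\Lambda^{-1}\|m''\|+\e\|m''\|_1$. As $\cA_1$ commutes with rotations, Lemmas \ref{lem:comp} and \ref{lem:bend}(a) give $\|\cA_1m''\|\lesssim\|\cA m\|+\|b\|_1+\e\|m\|$. Lemma \ref{lem:fast} now yields
\begin{equation}\label{fast}
\|m'\|+\|m'\|_1\lesssim y^*+(\e/\delta)\,x^*\,.
\end{equation}

\step{Step 2. The total energy.}
Expand $\mathcal Q(m_b+m',m_b+m')$. Use Lemma \ref{lem:bend}(c) for the first term. Use \eqref{QQ} and \eqref{fast} for the others, noting that $\|m_b\|_1\lesssim\|m\|$. This gives
\begin{equation}\label{xeq}
\p_tx\lesssim\e\,y^*+\e^2\delta^{-1}x^*\,.
\end{equation}

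\step{Step 3. The velocity of the bending wave.}
Let $\phi$ be any bending displacement, and let $\tilde\xi=\phi_jZ_j/J=\xi_\phi+O(\e)\phi$. We use the symmetry of $\Pi$ and the bound $\div(J\bu)=O(\e^2)$. They give
\[
\int I(\cA m')\cdot\phi\,dz=-\int_\B m'\big([\bu,\tilde\xi]-v[\tilde\xi]\big)J\,dy+O(\e^2\|m'\|\,\|\phi\|)\,.
\]
By Lemma \ref{lem:bend}(a), this is $O(\|m'\|\,\|\phi\|_1)$. Thus $\|(\e+|D_z|)^{-1}I(\cA m')\|\lesssim\|m'\|$.

Differentiate the definition of $b$ in time, and let $\dot b=(\p_tb_j)e_j$. Cauchy's estimate, \eqref{fast} and Lemma \ref{lem:bend}(a) give
\begin{equation}\label{bdot}
\|\dot b\|\lesssim(\e/\delta)\,y^*+\Lambda(\e/\delta)^2x^*\,.
\end{equation}

\step{Step 4. The axisymmetric part.}
Averaging the equation over rotations gives
\[
(\p_t+\cA_1)\av{m'}=-\av{m_{\dot b}}-(\p_zS_1+\e S_0)-\cK\av{(\Pi-\Pi_1)m'}\,,
\]
with $S_j$ as in Lemma \ref{lem:bend}(b). We estimate the three terms on the right.

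The first is $O(\e\|\dot b\|)$, because $\av{\xi_{\dot b}}=O(\e)\dot b$. The second is $O(\e^3\Lambda\delta^{-2}x^*)$.

In the third, $V=\av{(\Pi-\Pi_1)m'}$ is axisymmetric and divergence-free, with norm $O(\e\|m'\|)$. Its radial component is a $z$-derivative, and \eqref{radial} applies to the rest of $\cK V$. So this term is bounded by $\e^2\delta^{-1}(y^*+\e\delta^{-1}x^*)$.

Since $\cR\av{m'}=0$, Lemma \ref{lem:E}(a) and \eqref{bdot} now give
\begin{equation}\label{yeq}
\p_ty\lesssim\e^2\delta^{-1}y^*+\e^3\Lambda\delta^{-2}x^*\,.
\end{equation}

\step{Step 5. Conclusion.}
Return to the original time, and let $\tilde y=y/(\e\Lambda^{1/2})$. Then \eqref{xeq} and \eqref{yeq} become
\[
\p_tx\lesssim\Lambda^{1/2}(\tilde y^*+\delta^{-1}x^*)+\e^{-C}\delta^{-1}F\,,\qquad\p_t\tilde y\lesssim\Lambda^{1/2}\delta^{-1}(\tilde y^*+\delta^{-1}x^*)+\e^{-C}\delta^{-1}F\,.
\]
Let $\mathsf K=\sup e^{-\lambda\Lambda(t-t_0)}(\delta x+\delta^2\tilde y)$. We may assume that it is finite, by first decreasing $\rho$ slightly. For $j=1,2$ and fixed $w$,
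\[
\int_{t_0}^te^{\lambda\Lambda(t'-t_0)}\delta(t')^{-j-1}dt'\lesssim\lambda^{-1}e^{\lambda\Lambda(t-t_0)}\delta(t)^{-j}\,.
\]
Hence $\mathsf K\lesssim\Lambda^{1/2}\lambda^{-1}\mathsf K+\e^{-C}F$. Since $\lambda\sim\Lambda$, the first term is absorbed. Finally, $e^{\lambda\Lambda(t_1-t_0)}=\e^{-\rho_0/8}$. \qed

\section{Existence of the thin vortex patch: Proof of Theorem \ref{thm2}}\label{sec5}
We use the original variables again. All exponents $C$ below are independent of $N$. For a covariant vector field $f$, let
\[
\|f\|_\rho=\sup_{\cW_\rho}\|f\|_{H^k(\B)}\,,\qquad[f]_\rho=\|\dd f\|_\rho+\sup_{|w|<\rho}\|f(t_0,w)\|_{H^k(\B)}\,.
\]
The second quantity measures how far $f$ is from a function of $t+\e w_2$ which vanishes initially.

\begin{proposition}\label{prop:inv}
There is a linear operator $\mathcal S$ on covariant fields such that $\xi=\mathcal Sf$ vanishes at $t_0$ and satisfies
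\begin{align}
\|\cL\xi-f\|_{\rho-\delta}+[\xi]_{\rho-\delta}&\le\delta^{-C}e^{\e^{-C}}[f]_\rho\,,\label{S1}\\
\|\xi\|_{\rho-\delta}&\le(\e\delta)^{-C}\|f\|_\rho+\delta^{-C}e^{\e^{-C}}[f]_\rho\,.\label{S2}
\end{align}
\end{proposition}

\begin{proof}
\step{Step 1. A Cauchy--Kovalevskaya system.}
Write $\cL=\p_t+\Omega\cR+W\p_s+\mathcal B$. By Lemma \ref{lem:ell}, $\|\mathcal B\|\le\e^{-C}$ on $H^j$ for $j\le k$. Let
\[
\cL_2=\e^{-1}\p_{w_2}+\Omega\cR+W\p_{w_1}+\mathcal B\,,\qquad\nu=\e^{-2}L(t)/\Omega=1+O(\e)\,,
\]
with $L$ taken at the real time $t$. On covariant fields, $\cL=\dd+\cL_2$. The equation $\dd\xi+\nu\cL_2\xi=h$ reads
\begin{equation}\label{CK}
\xi_t+\e^{-2}L(t)\cR\xi=\e^{-1}(1-\nu)\,\p_{w_2}\xi-\nu W\p_{w_1}\xi-\nu\mathcal B\xi+h\,.
\end{equation}
Give $H^j$ a rotation-invariant norm in which each derivative carries a factor $\e^2$. The left-hand side of \eqref{CK} generates isometries. The coefficients of the $w$-derivatives are multipliers of norm $O(1)\ll\lambda$.

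Duhamel's formula is therefore a contraction for the norm
\[
\sup\big(\rho-\lambda(t-t_0)-|w|\big)\,e^{-4\|\mathcal B\|(t-t_0)}\|\xi\|_{H^j}\,.
\]
So \eqref{CK} has a unique solution on $\cW_\rho$. On $\cW_{\rho-\delta}$, it is bounded by $\delta^{-1}e^{\e^{-C}}$ times the data and the source. It is covariant, by uniqueness.

Let $\xi=\mathcal Sf$ be the solution with $h=\nu f$ and zero data. Then $\mathsf g=\dd\xi=-\nu(\cL_2\xi-f)$. Since $\dd$ commutes with $\cL_2$,
\[
\dd\mathsf g+\nu\cL_2\mathsf g=\nu\,\dd f+(L_t/L)\,\mathsf g\,,\qquad\mathsf g|_{t=t_0}=\nu f|_{t=t_0}\,.
\]
This is a system of the same type. It bounds $\mathsf g$, and hence $\cL\xi-f=(1-\nu^{-1})\mathsf g$. This proves \eqref{S1}.

\step{Step 2. Transport estimates.}
Suppose that a covariant tensor $\mathsf h$ vanishes at $t_0$ and solves $(\p_t+\Omega\cR+W\p_s)\mathsf h=F$. Then it solves \eqref{CK} with $\mathcal B=0$ and source $\nu F+(1-\nu)\dd\mathsf h$. So $\mathsf h$ is bounded in $H^j$ by $(\e\delta)^{-C}$ times $F$ and $\dd\mathsf h$.

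The same bound holds for vector fields and the operator $\p_t+[\bu,\cdot]$, with or without an added multiple of $W_s$. Indeed, the additional terms $-(\mathsf h\cdot\nabla\Omega)\p_\theta-(\mathsf h\cdot\nabla W)\p_s$ are triangular. We estimate first $\mathsf h\cdot\nabla\psi$, then the $s$-component, then the whole field. The only diagonal coefficient is $W_s=O(1)$.

\step{Step 3. Recovery of regularity.}
Call a quantity {\it controlled} in $H^j$ if it obeys the bound \eqref{S2} in that space. By \eqref{S1}, $\cL\xi$ is controlled in $H^k$, and so is $\dd\xi$. By \eqref{meq} and Proposition \ref{prop:lin}, $m=m(\xi)$ is controlled in $H$. Hence $v=v[\xi]$ is controlled in $L^2$. By Step 2, so is $\xi$.

Suppose that $\xi$ is controlled in $H^j$, with $j<k$. Cauchy's estimate controls $\xi_s$ and $\xi_t$, and the equation then controls $\cR\xi$. By Lemma \ref{lem:ell}, $v$, $v_s$ and $\cR v$ are controlled in $H^j$.

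Let $\mathsf k=\curl m$, computed in the flat coordinates, and let $\Theta=2(\p_s+q\p_\theta)$. Then
\[
\mathsf k_t+[\bu,\mathsf k]+W_s\mathsf k=[\Theta,v]-\Theta\div v+\curl m(\cL\xi)\,,\qquad\div v=-v\cdot\nabla\log J\,.
\]
Only the derivatives $v_s$ and $\cR v$ of $v$ appear on the right. By Step 2, $\mathsf k$ is controlled in $H^j$.

We now know the divergence and the curl of $v$, and its tangential derivatives, in $H^j$. These determine its normal derivative near $\p\B$, and interior elliptic regularity applies elsewhere. So $v$ is controlled in $H^{j+1}$. By Step 2, so is $\xi$. Induction on $j$ proves \eqref{S2}.
\end{proof}

We can now correct the approximate solution.

\step{Step 1. A cutoff in time.}
By \eqref{linid} and Lemma \ref{lem:ell}, the map $X+\xi\cdot\nabla X$ has zero residual if and only if
\[
\cL\xi=f_0+\mathcal N(\xi)\,,\qquad f_0=-(\nabla X)^{-1}R\,.
\]
Here $\|f_0\|_{\rho_0}\le\e^{N-C}$, $\mathcal N(0)=0$, and $\|D\mathcal N(\xi)\|\le\e^{-C}(\e^N+\|\xi\|_{H^k})$ for $\|\xi\|_{H^k}\le\e^C$. Let
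\[
\chi(t)=\tfrac12+\tfrac12\operatorname{erf}\big(\sinh\big((t-t_0/2)/\e\big)\big)\,.
\]
This function is holomorphic and bounded for $|\Im t|\le\e/2$.

Call a number {\it negligible} if it is at most $\exp(-\exp(\e^{-1/2}))$. Near $t_0$, the function $\chi$ is bounded by $\exp(-c\exp(\tau_0/(\e\Lambda)))$. The same bound holds for $1-\chi$ when $t\ge0$. Hence $[\chi f_0]_{\rho_0}$ remains negligible after multiplication by $e^{\e^{-C'}}$, for any fixed $C'$.

\step{Step 2. A finite iteration.}
For real $s$ and $t$, the equation
\begin{equation}\label{exact}
\Xi_t+\bu\cdot\nabla\Xi=U[X+\Xi]-U[X]-R
\end{equation}
is a transport equation along a smooth field tangent to $\p\B$. Its right-hand side is Lipschitz on the ball of radius $\e^C$ in $H^k$. Errors therefore grow by at most a factor $\exp(\e^{-C_1})$ on $[0,t_1]$, for some $C_1$.

Let $n_*=\lceil\e^{-C_1-1}\rceil$ and $\delta=\rho_0/(2n_*)$. Starting from $\xi_0=0$, define
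\[
\xi_{n+1}=\mathcal S\big(\chi f_0+\mathcal N(\xi_n)\big)\qquad\text{on }\cW_{\rho_0-(n+1)\delta}\,,\qquad n<n_*\,.
\]
With this choice of $\delta$, the first constant in \eqref{S2} is a fixed power of $\e^{-1}$. Choose $N$ large compared with that power and with the exponents above.

We have $[\mathcal N(\xi)]\le\|D\mathcal N\|\,[\xi]$. So each step multiplies $[\xi_n]$ by at most $e^{\e^{-C}}$, and these quantities stay negligible for all $n\le n_*$. By induction, $\|\xi_n\|\le\e^{N/2}$, and
\[
\|\xi_{n+1}-\xi_n\|\le\tfrac12\|\xi_n-\xi_{n-1}\|+\text{a negligible error}\,.
\]

\step{Step 3. The exact solution.}
The set $\cW_{\rho_0/2}$ contains $[t_0,t_1]\times\{0\}$. At $w=0$, the field $\xi_{n_*}\cdot\nabla X$ is real. It solves \eqref{exact} on $[0,t_1]$ up to an error at most $2^{-n_*}$ in $H^k$.

Since $2^{-n_*}\exp(\e^{-C_1})$ is smaller than every power of $\e$, the exact solution $\Xi$ of \eqref{exact} with the same value at $t=0$ exists on $[0,t_1]$. It satisfies $\|\Xi\|_{H^k}\le\e^{10}$.

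The map $\tilde X=X+\Xi$ is an $H^k$ embedding with zero residual. It defines a vortex patch solution with compactly supported vorticity, and hence with finite energy. Its boundary $\tilde X(\p\B,t)$ is of class $H^{k-0.5}$. The two-phase estimate in the proof of Lemma \ref{lem:ell} gives $H^k$ regularity of $u$ on each side.

Let $\gamma^\e$ be the curve in \eqref{ansatz}. The statements on the shape and the vorticity follow from \eqref{H1} and \eqref{H2}. Finally,
\[
\int\phi\cdot\omega\,dx=2\int_\B\phi(\tilde X)\cdot(\tilde X_s+q\tilde X_\theta)\,dy\,,
\]
which gives \eqref{conv}. \qed

\section{Smooth solutions: Proof of Theorem \ref{thm1}}\label{sec6}
We use the propagation of striated regularity \cite{GS,Da}, in the following form. Let $u$ be a finite-energy solution with compactly supported H\"older vorticity. Let $Y$ be a divergence-free field pushed forward by its flow. Suppose that $\|\nabla u\|_{L^\infty}\le K$ on a time interval. Then the $C^{1/2}$ norms of $Y$ and $\nabla_Yu$ on that interval are bounded in terms of $K$, the length of the interval, and the initial values of $\|u\|_{L^2}$, $\|Y\|_{C^{1/2}}$ and $\|\nabla_Y\omega\|_{L^\infty}$.

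\step{Step 1. Removing the jump.}
Fix $\e$, and let $u$ be the solution of Theorem \ref{thm2}. Extend $\tilde X(\cdot,0)$ and $q(\cdot,0)$ slightly beyond $\B$, and cut off $\beta$ there by a function of $\psi$. This extends the interior vorticity to a compactly supported, divergence-free $C^1$ field $\tilde\omega$. It is tangent to the level sets of $\psi$.

Let $\omega^h(0)=\phi_h(\psi)\tilde\omega$, where $\phi_h$ decreases smoothly from one to zero on $[1-h,1]$. Let $u^h$ be the corresponding classical solution. The initial velocity $u^h(0)$ is an average of the velocities of the patches $\{\psi<c\}$ with $c$ near one. So it is Lipschitz, uniformly in $h$.

Choose finitely many compactly supported, divergence-free $C^1$ fields $Y_i$, including $\tilde\omega$. We require that they be tangent to the level sets of $\psi$ near $\Gamma(0)$, and that they span at least a plane at each point of a large ball. Curls of cut-off functions provide such fields. Then $\nabla_{Y_i}\omega^h(0)$ is bounded uniformly in $h$.

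On any time interval where $\|\nabla u^h\|_{L^\infty}\le K$, the $L^2$ stability estimate gives $u^h\to u$ uniformly as $h\to0$, and the flows converge. By the striated estimate and compactness, the transported fields $Y_i^h$ and the derivatives $\nabla_{Y_i^h}u^h$ converge uniformly. In particular, $\omega^h$ is a transported cutoff times a field converging uniformly to the transport of $\tilde\omega$.

The gradient of a divergence-free field is determined by its curl and by its derivatives in two independent directions. Far from the patch, $\nabla u^h$ is bounded by the Biot--Savart law. Hence
\[
\limsup_{h\to0}\|\nabla u^h\|_{L^\infty}\le K_0\,,
\]
uniformly on the interval, where $K_0$ depends on $u$ but not on $K$.

Take $K$ larger than $K_0$ and than the initial bound. A continuity argument and the Beale--Kato--Majda criterion show that $u^h$ exists on $[0,T/\Lambda]$ for small $h$.

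Now fix such an $h$ and mollify the initial velocity. By continuous dependence in H\"older spaces and the same criterion \cite{MB}, we obtain $C^\infty$ solutions on the same interval. Their vorticity is uniformly close to $\omega^h$, and its support is close to that of $\omega^h$. This proves Theorem \ref{thm1} when $\gamma(\cdot,0)$ is analytic.

\step{Step 2. Smooth curves.}
Approximate $\gamma(\cdot,0)$ in $C^\infty$ by analytic unit-speed curves of length $2\pi$. By Section \ref{sec21}, the corresponding solutions $\gamma^j$ of \eqref{BF} converge to $\gamma$ in $C^\infty(\mathbb S^1\times[0,T])$. They are embedded for large $j$.

Choose $\e_j\downarrow0$ such that, for $\e\le\e_j$, Step 1 applies to $\gamma^j$ with errors at most $1/j$. Here the errors are measured in $C^j$ for the curves, and against test fields of Lipschitz norm at most one in \eqref{conv}. For $\e_{j+1}<\e\le\e_j$, let $u^\e$ be the solution associated with $\gamma^j$.

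The vorticities are bounded in $L^1$ and supported in a fixed compact set. So \eqref{conv} extends to all continuous $\phi$. \qed

\end{document}
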